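\documentclass[envcountsame]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\let\oldendproof\endproof
\renewcommand\endproof{~\hfill$\qed$\oldendproof}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ER}{\ensuremath{\exists\R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\spnewtheorem{openproblem}{Open Problem}{\bfseries}{\itshape}

\begin{document}
\title{On the Complexity of Drawing with Algebraic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A pseudoline arrangement is \emph{stretchable} if it can be drawn with straight lines, and deciding this is \ER-complete. We prove that the hardness survives when lines are replaced by arbitrary algebraic curves: for some $\eps>0$, it is \ER-hard to distinguish stretchable simple arrangements of $N$ pseudolines from those that have no drawing by curves of degree at most $N^\eps$. Our reduction also shows that every graph class between segment graphs and intersection graphs of connected planar semialgebraic sets of bounded complexity is \ER-hard to recognize, and that crossing minimization is \ER-hard for circular arcs, B\'ezier curves and splines of any fixed complexity.
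\end{abstract}

\section{Introduction}

An arc in the plane has \emph{degree at most $k$} if it lies in the zero set of a nonzero real polynomial of degree at most $k$. Segments have degree one and circular arcs have degree two. A spline with $p$ B\'ezier pieces of degree $d$ has degree at most $pd$. Thus bounded degree covers the usual ways of drawing an edge.

Many problems about straight-line drawings are complete for \ER, the existential theory of the reals. Their common source is the theorem of Mn\"ev~\cite{Mnev} and Shor~\cite{Shor} on the stretchability of pseudoline arrangements. Much less is known for curved drawings. Jungeblut~\cite{Jungeblut} proved that Lombardi drawability with a fixed rotation system is \ER-complete, by using the prescribed angles to turn circular arcs into hyperbolic lines. Other reductions likewise use special properties of the curves at hand to recover exact lines. One might hope that the hardness disappears once the curves have enough spare parameters and no angles are prescribed. Our main result says that it does not.

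\begin{theorem}\label{thm:main}
There is a constant $\eps>0$ such that it is \ER-hard to distinguish stretchable simple arrangements of $N$ pseudolines from simple arrangements that have no drawing by arcs of degree at most $N^\eps$.
\end{theorem}

The theorem is optimal up to the value of $\eps$, since a wiring diagram draws every arrangement with degree $O(N)$. The same reduction settles two families of problems in graph drawing. A semialgebraic set has \emph{complexity at most $k$} if it is a Boolean combination of at most $k$ polynomial inequalities of degree at most $k$.

\begin{theorem}\label{thm:graphs}
Fix $k$. Let $\mathcal G$ be a graph class that contains all segment intersection graphs and consists of intersection graphs of connected semialgebraic subsets of $\R^2$ of complexity at most $k$. Then recognizing $\mathcal G$ is \ER-hard.
\end{theorem}

\begin{theorem}\label{thm:crossing}
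Fix $k$. Given a graph $G$ and a number $c$, it is \ER-hard to distinguish whether $G$ has a straight-line drawing with at most $c$ crossings, or every drawing of $G$ with edges of degree at most $k$ has more than $c$ crossings.
\end{theorem}

A drawing by algebraic curves need not contain anything straight, so we work with approximate lines. An arc of bounded degree behaves irregularly in only a few places. We therefore let every pseudoline take part in many copies of one gadget, and show that some copy is almost straight in suitable coordinates. This copy performs approximate arithmetic. We use the arithmetic to confine another copy to a much smaller region, where the same curves are much straighter. The error is squared in each step, and after polynomially many steps an approximate solution implies an exact one.

\subsection{Related Work}

Goodman and Pollack~\cite{GP} studied realizations of pseudoline arrangements by graphs of polynomials. Counting shows that no fixed degree suffices for all arrangements; see also Eppstein, van Garderen, Speckmann and Ueckerdt~\cite{EGSU}. Realizability is \ER-complete for lines in the hyperbolic plane~\cite{BBDJ}, for circles~\cite{KangMuller,FS} and for unit circles~\cite{Penny}. Dorfer, Hahn, Kirn, Miltzow and Vogtenhuber~\cite{Dorfer} study hardness of approximation for order types and straight-line stretchability.

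Recognizing intersection graphs is \ER-complete for segments~\cite{KM} and for convex sets~\cite{Schaefer}. Closest to our work, Hoffmann, Miltzow, Weber and Wulf~\cite{HMWW} prove the same for polylines with a fixed number of bends. They force all bends to be spent outside a region, in which the polylines are then straight. Kratochv\'il~\cite{Kratochvil} showed NP-hardness for all classes between segment graphs and string graphs. Bienstock~\cite{Bienstock} reduced stretchability to the rectilinear crossing number, and we derive Theorem~\ref{thm:crossing} by a variant of his construction.

Computing with tiny numbers at doubly exponential precision, in order to absorb nonlinear error terms, is an idea of Miltzow and Schmiermann~\cite{MS}. They have exact addition and known constraint functions. We have neither, and most of our work goes into finding a place where an unknown drawing is under control.

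\section{Preliminaries}

\subsection{Complexity Class \ER}

The class \ER\ consists of the problems that reduce in polynomial time to the solvability of polynomial equations and inequalities over $\R$. We reduce from the \ER-complete problem ETR-INV~\cite{AAM}. An instance $I$ has variables ranging over $[1/2,2]$ and equations of the forms $x=1$, $x+y=z$ and $xy=1$. Let $n$ be its size. Applying the bound of Jeronimo, Perrucci and Tsigaridas~\cite{JPT} to the sum of the squared errors gives the following: if $I$ is unsatisfiable, then every assignment within the range violates some equation by at least $2^{-2^{O(n)}}$.

\subsection{Drawings of Pseudolines}

A \emph{pseudoline arrangement} is a set of $x$-monotone curves, any two of which are disjoint or meet in a single crossing. It is \emph{simple} if any two cross and no three have a common point. We fix a large disk containing all crossings, and cut off each pseudoline at two \emph{terminals} just inside the disk. A \emph{drawing} is the image of the resulting arcs under a homeomorphism of the plane.

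We need a more permissive notion. Draw two parallel copies of each pseudoline $\ell$, one closely on each side, up to the boundary of the disk. These are the \emph{walls} of $\ell$, and the region between them is its \emph{tube}. A \emph{loose drawing} consists of a homeomorphism $\Phi$ of the plane and, for each $\ell$, an arc $\tilde\ell$ in its tube that joins its terminals. It has degree at most $k$ if all $\Phi(\tilde\ell)$ do. The arcs may backtrack, and may cross repeatedly where their tubes cross. Still, the first intersections of $\tilde\ell$ with the other arcs occur in the right order, and every intersection of two arcs is on the right side of every third arc. As $\Phi$ is arbitrary, we may fix any picture of the arrangement and assume that the tubes are as thin as we like.

We build arrangements by \emph{blowing up} a line arrangement. Every line is replaced by a thin \emph{bundle} of parallel lines. In a small disk around each \emph{multiple point}, where three or more lines meet, we insert a prescribed arrangement of the bundles involved. Suppose that each member of each bundle can be given an offset from its original line so that the offset lines realize all prescribed arrangements. Scaling all offsets by a small factor then realizes the blow-up by straight lines.

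\subsection{Tame Functions}

Let $k\ge2$. A set or function is \emph{tame} if it is defined by a first-order formula with $O(1)$ variables and $k^{O(1)}$ polynomials of degree $k^{O(1)}$. The coefficients are arbitrary reals. Arithmetic operations, derivatives, inverses and compositions preserve tameness, and we only ever nest a bounded number of them. Cylindrical algebraic decompositions have polynomial size in fixed dimension~\cite[Chapters 5 and 11]{BPR}. Hence arcs of degree at most $k$ are tame, and the following hold with $K=k^{O(1)}$.
\begin{description}
\item[(T1)] A tame function on an interval can be cut into at most $K$ pieces such that, in the interior of each, it is $C^2$, has constant sign, and is constant or strictly monotone. A tame arc can be cut into at most $K$ vertical segments and graphs of such pieces.
\item[(T2)] Any two tame functions $U,V$ on an interval satisfy $P(U,V)=0$ for a nonzero polynomial $P$ of degree at most $K$.
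\end{description}
We fix $K$ large enough for all uses of these facts and of the next lemma. Its proof is the standard dominant-term argument, as in~\cite{Bergman}.

\begin{lemma}\label{lem:growth}
Let $U,V$ be positive continuous tame functions on an interval.
\begin{enumerate}
\item[(a)] The interval can be cut into at most $K$ pieces such that, on each, some $i\log U+j\log V$ varies by at most $K$. Here $(i,j)\ne(0,0)$ are integers with $|i|,|j|\le K$.
\item[(b)] If the interval has length at least one and $V$ is $C^1$, then $|V'|\le KV$ at some point.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $P$ from (T2). Cut the interval so that, on each piece, the same two terms of $P(U,V)$ are largest in absolute value. Since the terms sum to zero, the ratio of these two absolute values lies between one and the number of terms.

(b) By (T2) there is a relation $\sum_j p_j(x)V(x)^j=0$ of degree $d=k^{O(1)}$. The nonzero $p_j$ have at most $d(d+1)$ complex roots. So some subinterval of length $1/(3(d+1)^2)$ is at least its own length away from all of them. There each $\log|p_j|$ varies by at most $d$. At every point, two nonzero terms agree in absolute value up to a factor $d+1$. Hence $\log V$ takes its values in $(d+1)^2$ intervals of length $3d$. By continuity it varies by at most $3d(d+1)^2$. Now apply the mean value theorem.
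\end{proof}

\section{Complexity of Curved Drawability}

All our results follow from one reduction.

\begin{theorem}\label{thm:reduction}
Given an instance $I$ of ETR-INV of size $n$ and an integer $k$, one can construct in time $(nk)^{O(1)}$ a simple pseudoline arrangement $\calA$ with the following properties. If $I$ is satisfiable, then $\calA$ is stretchable. If $\calA$ has a loose drawing of degree at most $k$, then $I$ is satisfiable.
\end{theorem}

After rewriting $I$, we encode it in an arrangement $\calC$ that works for a restricted kind of drawing, which we call flat. We then combine many copies of $\calC$ so that one of them must be drawn flat. Let $\nu$ be the maximum of $n$, $k$ and a large constant. A rational number is \emph{short} if its numerator and denominator are at most $\nu^{O(1)}$ in absolute value.

\subsection{A System of Inequalities}

We use positive variables and homogeneous strict inequalities of two kinds. \emph{Additive inequalities} are $a+b<c$ and $c<a+b$, with distinct variables. \emph{Ratio inequalities} are $a/b<c/d$. An \emph{$e$-solution} is a positive assignment that satisfies all inequalities once their right sides are multiplied by $1+e$.

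\begin{lemma}\label{lem:system}
One can construct in time $\nu^{O(1)}$ a system $\calS$ with special variables $\one$ and $\theta$, a partition of its ratio inequalities into triples, and an integer $\nu\le J=O(\nu)$, such that the following hold with $\eta=2^{-2^J}$.
\begin{enumerate}
\item[(a)] Give each ratio inequality $\rho$ a number $\sigma_\rho\in[0.9,1.1]$, with product one in each triple. If $I$ is satisfiable, then $\calS$ has a solution in which, for each $\rho\colon a/b<c/d$, both $d/b$ and $c/a$ equal $\sigma_\rho+O(2^{-\nu})$.
\item[(b)] Let $e$ be at most a small constant. In an $e$-solution, the additive inequalities alone confine all variables of ratio inequalities to $[\one/3,3\cdot\one]$. Moreover, $\theta\le(\eta+O(e))\one$.
\item[(c)] If $\calS$ has an $\eta$-solution, then $I$ is satisfiable.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $\one=1$ and put $\delta_0=1$. Require
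\[
\delta_i/3<\delta_{i+1}<\delta_i/2\quad(0\le i<\nu),\qquad
\delta_{i+1}<\delta_i^2\quad(\nu\le i<\nu+J),
\]
and write $\delta=\delta_\nu$ and $\theta=\delta_{\nu+J}$. For every variable $x$ of $I$ take a variable $\bar x$, standing for $\delta x$, and take one more variable $q$. Require $q=\delta^2$ and $\delta/2\le\bar x\le2\delta$, as well as $\bar x=\delta$, $\bar x+\bar y=\bar z$ or $\bar x\bar y=q$ for each equation of $I$. All of these conditions are required only up to an additive error less than $\theta$.

Every linear inequality above is equivalent to $O(1)$ additive inequalities with fresh variables. The others compare a product $ab$ with a linear expression $\lambda$, that is, they compare $(1+a)(1+b)$ with $1+a+b+\lambda$. Introduce fresh variables that bound these three linear expressions from the appropriate sides. What remains is a ratio inequality among the fresh variables and $\one$. Replace every ratio inequality $a/b<c/d$ by the triple $a/b<a'/b'<a''/b''<c/d$. Finally, require all variables of ratio inequalities to lie in $(1/2,2)$.

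For (a), a solution of $I$ gives a solution in which the four variables of each original ratio inequality are $1+O(\delta)$. Choose $a'/a$ and $a''/a'$ to be the first two numbers of the triple, and choose $b',b''$ to satisfy the chain.

The first claim of (b) is immediate. In an $e$-solution, the linear inequalities hold with relative error $O(e)$, so $4^{-\nu}\le\delta\le1/4$. For $i\ge\nu$ we get $\delta_{i+1}\le\delta_i^2+Ce$ with a constant $C$, and induction yields $\delta_{\nu+j}\le4^{-2^j}+4Ce$. This bounds $\theta$.

For (c), an $\eta$-solution satisfies all conditions on the $\bar x$ and $q$ up to $O(\eta)$. The numbers $\bar x/\delta$, moved into $[1/2,2]$, then satisfy $I$ up to $O(16^\nu\eta)$. If $J/\nu$ is a large constant, this is impossible for unsatisfiable $I$.
\end{proof}

\subsection{Flat Drawings}

Fix distinct short numbers $\sigma_\rho\ne1$ as in Lemma~\ref{lem:system}(a). We encode $\calS$ by a \emph{gadget} in the $(x,y)$-plane. Its \emph{main lines} are horizontal, vertical or diagonal (of slope one). In addition, each $\rho$ has a \emph{free line} of slope $\sigma_\rho$.

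A \emph{strip} is a pair of parallel lines. Let $H$ be a horizontal strip and $V$ a vertical strip. A line \emph{certifies} $H<V$ if it crosses both lines of $H$ between its two crossings with $V$. Certifying $V<H$ is defined symmetrically. For a straight line of slope $\sigma$, these imply $|H|<\sigma|V|$ and $\sigma|V|<|H|$ for the widths, respectively. A \emph{link} is a new diagonal that certifies one such inequality. To link two vertical strips we use two links and a fresh horizontal strip. The gadget has the following parts.
\begin{itemize}
\item Each variable $a$ has a vertical strip $V_a$.
\item An inequality $a+b<c$ has three horizontal lines, forming adjacent strips $H_1,H_2$ with union $H$, and links $V_a<H_1$, $V_b<H_2$, $H<V_c$. For $c<a+b$ the links are reversed. A link at $H_1$ or $H_2$ crosses the third horizontal line outside its vertical strip. A link at $H$ crosses the middle line inside its vertical strip.
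\item The free line of $a/b<c/d$ passes through $2K$ successive \emph{windows}, each formed by fresh strips $H$ and $V$. In odd windows it certifies $V<H$, and we link $V_a<V$ and $H<V_c$. In even windows it certifies $H<V$, and we link $V<V_b$ and $V_d<H$.
\item The \emph{frame} is the rectangle formed by fresh strips $H_0$ and $V_0$, with links $H_0<V_\theta$ and $V_0<V_\theta$.
\end{itemize}

To specify all other crossings, collapse each strip, or triple of horizontal lines, to a single line. The resulting \emph{skeleton} has vertical lines $x=\alpha_i$, horizontal lines $y=\beta_j$ and free lines $y=\sigma_\rho x+\gamma_\rho$. The frame has $\alpha_0=\beta_0=0$, a window has $\beta_j=\sigma_\rho\alpha_i+\gamma_\rho$, and a link is the diagonal through the corresponding point $(\alpha_i,\beta_j)$. Add the lines $y=x$ and $y=\sigma_\rho x$. Choose the remaining parameters to be short and such that the only multiple points are the origin and one triple point for each link and each window (Lemma~\ref{lem:generic} in the appendix).

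Let $\calC_0$ be empty. Obtain $\calC_{j+1}$ by blowing up the skeleton to a gadget and placing $\calC_j$ in the middle of its frame. The pseudolines of $\calC_j$ follow the skeleton lines through the origin. Its diagonals and free lines leave the frame through the vertical sides. The \emph{cluster} is $\calC=\calC_{J+3}$.

\begin{lemma}\label{lem:straightcluster}
If $I$ is satisfiable, then $\calC$ is realized by horizontal, vertical and diagonal main lines and by free lines of slopes $\sigma'_\rho=\sigma_\rho+O(2^{-\nu})$.
\end{lemma}

\begin{proof}
Take the solution from Lemma~\ref{lem:system}(a), and pick $\sigma'_\rho$ strictly between $d/b$ and $c/a$. Build the skeleton with these slopes. Its multiple points persist by construction. All other determinants and differences that decide its combinatorial type are at least $\nu^{-O(1)}$ in absolute value, so they keep their signs.

Give $V_a$ width $a$. Since the inequalities are strict, the other strips can be given widths that agree with all links and windows, and we may take $|H_0|=10|V_0|$. Center the windows and the frame at their skeleton points. Slide each link to a position where it has the prescribed crossings. Put a tiny realization of $\calC_j$, which exists by induction, at the origin. These offsets realize $\calC_{j+1}$.
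\end{proof}

For the converse, let $C$ be a constant and let $c_0>0$ be sufficiently small in terms of $C$. A loose drawing of $\calC$ in the $(u,w)$-plane is \emph{flat} if:
\begin{description}
\item[(F1)] The main lines are graphs of $C^2$ functions $g(u)$ with $|g''|\le1$, and $u$ increases in the direction of increasing $x+y$. Their domains contain a common interval over which all their crossings lie. The slopes $g'$ lie in $[1/C,C]$ for vertical lines, in $[-C,-1/C]$ for horizontal lines, and in $[-1/(2C),1/(2C)]$ for diagonals.
\item[(F2)] On that interval, main lines of equal direction satisfy $|g_1'-g_2'|\le K|g_1-g_2|$.
\item[(F3)] The outermost frame has diameter at most $c_0/K$.
\item[(F4)] Along each free line, every linear function has at most $K$ monotone pieces.
\end{description}

\begin{lemma}\label{lem:flat}
If $\calC$ has a flat drawing, then $I$ is satisfiable.
\end{lemma}

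\begin{proof}
By (F1), two main lines cross at most once, so they form the same arrangement as in $\calC$. Consider a gadget that lies inside a frame of diameter $\tau\le c_0/K$, and put $e=K\tau$. We show that it yields an $O(e)$-solution of $\calS$.

Restrict $u$ to the range of the enclosing frame, and fix $u_0$ in this range. Two main lines of the gadget with equal direction differ by $O(\tau)$. By (F1) and (F2), all slopes of one direction therefore agree up to $O(e)$ with one \emph{ideal slope}. By (F2), $g_1-g_2$ is constant up to a factor $1+O(e)$. Choose linear coordinates, again called $(x,y)$, in which the three ideal directions, oriented by increasing $u$, are $(1,0)$, $(0,1)$ and $(1,1)$. This change of coordinates has bounded distortion.

Define the \emph{width} of a strip by replacing its curves with the lines of ideal slope that meet them at $u_0$. Widths of adjacent strips add exactly. If a main line $g$ crosses $g_1$ at $u_1$ and $g_2$ at $u_2$, then
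\[
(u_2-u_1)\,(g-g_1)'(\zeta)=(g_2-g_1)(u_2)
\]
for some intermediate $\zeta$. Thus the vector along which $g$ crosses a strip equals its ideal value with \emph{relative} error $O(e)$, however thin the strip is. It follows that all links hold up to a factor $1+O(e)$. So do the additive inequalities, when each variable $a$ is given the value $|V_a|$.

Suppose that some ratio inequality has $d/b>(1+C'e)\,c/a$, where $C'$ is a large constant. Let $\sigma$ be the geometric mean of $d/b$ and $c/a$. By Lemma~\ref{lem:system}(b), $\sigma\in[1/9,9]$. The function $\varphi=y-\sigma x$ increases upwards along vertical lines and decreases to the right along horizontal lines. From the lower left to the upper right corner of a window, it changes by
\[
(1+O(e))|H|-(1+O(e))\sigma|V|.
\]
By the links, this is negative in odd windows and positive in even windows. In an odd window, the free line meets the left side, where $\varphi$ is at least its value at the lower left corner. Later it meets the right side, where $\varphi$ is at most its value at the upper right corner. So $\varphi$ drops. In an even window the free line goes from the bottom side to the top side, and $\varphi$ rises in the same way. These $2K$ alternations contradict (F4). Hence the widths form an $O(e)$-solution.

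We have $\one=O(\tau)$, and the frame of the present gadget has diameter $O(\theta)$. Let $\tau_0,\tau_1,\dots$ be the diameters of the nested frames, and let $e_j=K\tau_j$. Lemma~\ref{lem:system}(b) gives $e_{j+1}\le C''\max(\eta,e_j)\,e_j$ for a constant $C''\ge1$. By (F3), $C''e_0\le1/2$. Therefore $e_J\le\eta$ and $e_{J+1}\le C''\eta^2$. The innermost gadget thus yields an $\eta$-solution, and Lemma~\ref{lem:system}(c) applies.
\end{proof}

\subsection{Enforcing Flatness}

We now use coordinates $(s,t)=(x+y,y-x)$, in which the main lines have slopes $-1$, $1$ and $0$. Choose even integers $m,F,r,S,E,T$ in this order. Each is a sufficiently large polynomial in $K$, $|\calC|$ and its predecessors. Put $Z=(r+4)S$. The \emph{box} $Q=[-2S,2S]\times[-2ES,2ES]$ receives the following \emph{pattern}.
\begin{itemize}
\item The \emph{rulers} are the lines $t=\lambda s+\beta$ with integers $0\le\lambda\le r$ and $|\beta|\le2S$.
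\item For every integer $s$ with $|s|\le S$, the \emph{tent} at $s$ consists of the two lines through $(s,Z)$ with slopes $\pm100rZ$.
\item Through every point of the \emph{lattice} $\frac1F\mathbb Z^2$ in $[0,3m]^2$, we draw one line in each direction that occurs in $\calC$.
\end{itemize}
As $E$ is large, all these lines leave $Q$ through its left and right sides. Translate box and pattern by $(5Si,5ESj)$ for $0\le i,j<T$, identifying equal lines. There are $T^2$ boxes, but each ruler or tent line has at most $2ET$ distinct translates, because its slope is an integer of absolute value less than $E$. Add a second copy of everything by applying $(s,t)\mapsto(t/E,Es)$. This map permutes the boxes. The lines of the second copy leave their boxes through the top and bottom sides, and the two copies have no direction in common.

Shift the rulers and tent lines by tiny amounts that depend only on their slopes, and shift the second copy by a tiny vector. We neglect these shifts in estimates. By Lemma~\ref{lem:generic}, the shifts and the $\sigma_\rho$ can be chosen short and such that each multiple point is a lattice point of one copy and lies only on lines of the third kind from that copy. Blow up every line of the third kind to the pseudolines of $\calC$ with its direction. At each multiple point, insert the corresponding subarrangement of $\calC$. Every lattice point of a pattern now carries a cluster, and many clusters share each main line.

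Finally, rotate slightly so that no line is vertical. In each parallel class, let the topmost pseudoline cross all others far to the right, then the next one, and so on. The result is the simple arrangement $\calA$. It is computable in polynomial time.

\begin{lemma}\label{lem:yes}
If $I$ is satisfiable, then $\calA$ is stretchable.
\end{lemma}

\begin{proof}
As in Lemma~\ref{lem:straightcluster}, replacing $\sigma_\rho$ by $\sigma'_\rho$ does not change the type of the line arrangement. The straight cluster provides offsets that realize its blow-up. In each parallel class, rotate the $i$-th line from the bottom clockwise by $\eps_i$, where $0<\eps_1\ll\eps_2\ll\dots\ll1$. This creates the remaining crossings.
\end{proof}

From now on, fix a loose drawing of $\calA$ of degree at most $k$, with very thin tubes. Write $\Phi=(X,Y)$. After a rotation, no drawn arc contains a vertical segment. Our first goal is a box in which the rulers can be compared along the vertical lines of the drawing.

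\begin{lemma}\label{lem:box}
After possibly exchanging the two copies and reflecting the drawing, some box, which we identify with $Q$, has the following properties. Each of its rulers $f$ has a subarc across $Q$ that is drawn as the graph of a tame function $\hat f(X)$. There are numbers $\xi_{-S}<\dots<\xi_S$ such that:
\begin{enumerate}
\item[(a)] The set $X=\xi_s$ contains an arc $\Gamma_s$ that crosses each of these subarcs once, and whose abscissa stays within $1/(40r)$ of $s$.
\item[(b)] If two rulers have heights $g(s)\ge f(s)+1$, then $\hat g(\xi_s)>\hat f(\xi_s)$.
\item[(c)] For parallel rulers $f_1,\dots,f_4$ and integers $|c_i|\le110m$, the function $\sum c_i\hat f_i$ has constant sign on $[\xi_{-S},\xi_S]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the drawn rulers and tent lines of both copies into graphs of functions, and mark the cut points. Consider any four parallel rulers from a common box, one graph from each, and a combination as in (c). On these graphs, mark the points above the abscissas where the sign of the combination changes. By (T1), the number of marks per line is bounded by a polynomial that does not involve $T$. The number of rulers and tent lines is linear in $T$. So one of the $T^2$ boxes contains no preimage of a mark. For each of its rulers and tent lines, choose a subarc across the box. Then $X$ is strictly monotone on each chosen subarc.

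For a tent, let $p$ be a common point of its two subarcs. Follow the level curve $X=X(p)$ in both directions until it reaches $\partial Q$. The resulting arc meets every chosen subarc at most once, and changes sides there. Its two halves therefore lie in opposite wedges of the tent, up to the width of the tubes. For a tent of the first copy, either the arc joins the left and right sides of $Q$, or one half descends through the lower wedge. For the second copy, the first alternative means joining the top and bottom sides. The first alternative cannot occur in both copies: the two level arcs would meet, and hence coincide. By symmetry, assume that it never occurs in the first copy.

The descending half for the tent at $s$ starts above all rulers and ends below them. Let $\Gamma_s$ be its part until it first reaches height $-Z$, and let $\xi_s$ be its $X$-value. The steepness of the tent gives (a). Each ruler meets the arcs $\Gamma_s$ in the order of $s$, so we may assume that $\xi_s$ increases. Parallel rulers are disjoint, so $Y$ is monotone in the same direction on all $\Gamma_s$. We may assume that it decreases downwards. In the situation of (b), $\Gamma_s$ crosses $g$ before $f$, which proves (b). The absence of marks gives (c).
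\end{proof}

The rulers might still be spaced very unevenly. For example, $(s,t)\mapsto(e^{Ls},e^{Lt})$ maps all lines of small integer slope to curves of small degree, for arbitrarily large $L$. The many slopes of the rulers exclude such behavior. Let $h_i$ be the ruler $t=3i$ for $0\le i\le m$, and let $G_i=\hat h_{i+1}-\hat h_i$ for $0\le i<m$.

\begin{lemma}\label{lem:gaps}
On $[\xi_{-S},\xi_S]$ we have $G_j\le10\,G_i$ for all $i,j$.
\end{lemma}

\begin{proof}
Otherwise $G_j>10\,G_i$ holds on the whole interval, by Lemma~\ref{lem:box}(c). Assume $j>i$; the other case is the same with up and down exchanged.

We first show that distances grow exponentially with height. Let $d_p$ be the ruler $t=s+p$, and let $D_p=\hat d_{p+1}-\hat d_p$. Given $|p|\le S/2$, put $s=3i+1-p$. At $\xi_s$, Lemma~\ref{lem:box}(b) shows that $D_p<G_i$, and that $G_j$ is less than the sum of the five $D_{p'}$ with $|p'-p-3(j-i)|\le2$. So $D_{p'}>2D_p$ for some $p<p'\le p+3m$. By Lemma~\ref{lem:box}(c), this holds on the whole interval.

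Put $U_f=\hat f-\hat d_{-S/2}$ and $\mu_p=\max\{D_l:-S/2\le l<p\}$. For $-S/2<p\le S/2$ we have $\mu_{p+3m}\ge2\mu_p$, and thus $\mu_p\le U_{d_p}\le6m\mu_p$. Consequently there is an integer $R=O(m(K+\log m))$ such that
\begin{equation}\label{eq:exp}
g(s)\ge f(s)+R\quad\Longrightarrow\quad \log U_g(\xi_s)-\log U_f(\xi_s)>K,
\end{equation}
for all rulers with $|f(s)-s|,|g(s)-s|\le S/3$.

Let $L=19K(r+1)^2$ and $L'=2RLr$. For $1\le l\le L$, the $l$-th \emph{stretch} is $[\xi_{2Rl-R},\xi_{2Rl+R}]$. It has $L'$ \emph{pencils}, each consisting of the $r+1$ rulers through a point $(2Rl,h)$ with $1\le h\le L'$. At most $3(r+1)L'$ rulers occur in pencils. As $S$ is large, these rulers have $U_f>0$ on all stretches, and \eqref{eq:exp} applies to them.

Call a pair $f,g$ of these rulers \emph{bad} for a stretch if the stretch contains a cut point of Lemma~\ref{lem:growth}(a) for $U_f,U_g$. Each pair is bad for at most $2K$ stretches, and in each stretch it determines at most one pair of pencils. There are $LL'^2>2K\cdot9(r+1)^2L'^2$ ways to choose a stretch and an ordered pair of its pencils. So for some choice, no ruler of the first pencil forms a bad pair with a ruler of the second.

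Let $\Delta_f$ be the increment of $\log U_f$ over this stretch. Two rulers of one pencil are at least $R$ apart at both ends, in opposite orders. By \eqref{eq:exp}, their increments differ by more than $2K$. In particular, the second pencil contains a ruler $g$ with $|\Delta_g|>K$. For each $f$ in the first pencil, Lemma~\ref{lem:growth}(a) gives $|i_f\Delta_f+j_f\Delta_g|\le K$, which forces $i_f\ne0$. As $r\ge(2K+1)^2$, two rulers $f,f'$ have the same pair of coefficients. Then $|\Delta_f-\Delta_{f'}|\le2K$, a contradiction.
\end{proof}

We can now change coordinates so that the drawing has the right shape on a large scale.

\begin{lemma}\label{lem:chart}
There are a square $\Sigma\subset[0,3m]^2$ of side $m'=\lfloor m/K\rfloor$ and a continuous injection $\Psi=(u,w)\colon\Sigma\to\R^2$ that maps every subarc of every $\tilde\ell$ in $\Sigma$ to a tame arc. For points $p=(s,t)$ and $p'=(s',t')$ with $s\le s'$,
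\begin{equation}\label{eq:coarse}
(s'-s)/C_0-C_0\le u(p')-u(p)\le C_0(s'-s)+C_0,
\end{equation}
and the same holds for $w$ and $t$. Here $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Define $w(X,Y)=10\,(Y-\hat h_0(X))/G_0(X)$ and $u(X)=w(X,\hat d_0(X))$, where $d_0$ is the ruler $t=s$. For fixed $X$, the values of $w$ on $h_i$ and $h_{i+1}$ differ by between $1$ and $100$, by Lemma~\ref{lem:gaps}. By Lemma~\ref{lem:box}(c), $w$ passes no integer along $h_i$, so it varies there by at most one.

Every $p=(s,t)\in[10,3m-10]^2$ is enclosed by $\Gamma_{\lfloor s\rfloor-1}$, $\Gamma_{\lfloor s\rfloor+2}$ and two rulers $h_i$ within distance four. This region is drawn between two vertical lines and two graphs, which gives the estimate for $w$. The point of $d_0$ with the same $X$-value as $p$ is within $O(1)$ of $(s,s)$, which gives the estimate for $u$.

By (T1) and \eqref{eq:coarse}, $u$ is strictly increasing on some $[\xi_{s_1},\xi_{s_2}]$ with $10\le s_1$, $s_2\le3m-10$ and $s_2-s_1\ge m'+6$. Choose $\Sigma$ between $\Gamma_{s_1}$ and $\Gamma_{s_2}$, at heights in $[10,3m-10]$.
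\end{proof}

\begin{lemma}\label{lem:findflat}
Under $\Psi$, some cluster has a flat drawing formed by subarcs of the $\tilde\ell$.
\end{lemma}

\begin{proof}
Let $C=2C_0^2$. Consider the clusters in the square concentric with $\Sigma$ and of half its side. There are $\Theta(m'^2F^2)$ of them, but together they have only $O(|\calC|m'F)$ main lines. For each main line, choose a subarc across $\Sigma$. Cut its image into vertical segments and $C^2$ graphs $g$ on which the following functions have constant sign:
\[
|g''|-1,\qquad g'\pm C,\qquad g'\pm1/C,\qquad g'\pm1/(2C).
\]
For any two graphs $g_1,g_2$ from distinct main lines of one bundle, also cut where the sign of $|g_1'-g_2'|-K|g_1-g_2|$ changes. Each line receives $O(|\calC|K^3)$ cut points.

Let $L_0$ be a large constant. Call a cluster \emph{good} if none of its main lines has a cut point within distance $L_0$ of it in the $(s,t)$-plane. A cut point spoils $O(F)$ clusters, so at most $O(|\calC|^2K^3m'F^2)$ clusters are not good. As $m$ is large, at least half of the clusters are good.

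At a good cluster, represent each main line by a subarc across the disk of radius $L_0$. By \eqref{eq:coarse}, these subarcs are graphs whose domains share a long interval containing all their crossings. Also by \eqref{eq:coarse}, their chords have slopes strictly within the ranges of (F1). The mean value theorem and the constant signs give the same ranges for $g'$ everywhere. Since the interval is long and $g'$ is bounded, $|g''|\le1$ holds somewhere, hence everywhere. Parallel main lines are disjoint, so Lemma~\ref{lem:growth}(b) gives (F2) somewhere, hence everywhere. Representing the free lines by subarcs as well, we get (F4) from (T1).

It remains to obtain (F3). The sides of the outermost frames of good clusters are non-overlapping pieces of $O(m'F)$ tame arcs. Each of these arcs has length $O(Km')$, as it consists of $K$ monotone pieces in a set of diameter $O(m')$. So some good cluster has a frame of perimeter $O(K/F)$. This is at most $c_0/K$, as $F$ is large.
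\end{proof}

\begin{proof}[of Theorems~\ref{thm:reduction} and~\ref{thm:main}]
Theorem~\ref{thm:reduction} follows from Lemmas~\ref{lem:yes}, \ref{lem:findflat} and~\ref{lem:flat}. For Theorem~\ref{thm:main}, take $k=n$. Then $N\le n^{1/\eps}$ for a constant $\eps>0$, so $N^\eps\le k$.
\end{proof}

\section{Intersection Graphs and Crossing Numbers}

Let $\calA$ be an arrangement of $N$ pseudolines from Theorem~\ref{thm:reduction}. The $2N$ walls and the boundary of the disk form a plane graph. Join each terminal to the four corners of its cell, and call the result $D$. Every face of $D$ is bounded by a cycle, and any two faces meet in at most a vertex or an edge. So $D$ is $3$-connected. By Whitney's theorem, every crossing-free drawing of $D$ is the image of $D$ under a homeomorphism of the sphere.

Suppose that we have such a drawing and, for each $\ell$, an arc of degree at most $k$ that joins the two end cells of its tube and avoids its walls and the boundary cycle. Apply a circle inversion centered in the image of the outer face. This at most doubles the degrees, so we obtain a loose drawing of degree at most $2k$. In the other direction, if $\calA$ is stretchable, then $D$ and the pseudolines can be drawn together with straight edges.

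\begin{proof}[of Theorem~\ref{thm:graphs}]
Subdivide every edge of $D$ three times. Add a clique with one vertex $v_\ell$ for each $\ell$. Join $v_\ell$ to the terminals of $\ell$ and to the middle vertices of the edges that $\ell$ crosses. Call this graph $G$.

Suppose that $\calA$ is stretchable. In the straight drawing, put each middle vertex at the crossing on its edge, if there is one. Represent $v_\ell$ by $\ell$, the vertices of $D$ and the middle vertices by tiny segments of generic direction, and the remaining vertices by the halves of the edges. Slide the segments that end at a common point slightly apart along the tiny segment there. This shows that $G$ is a segment graph.

Conversely, let $G\in\mathcal G$. By cylindrical decomposition, any two points of a connected set of complexity at most $k$ are joined within the set by an arc of degree at most some $k'=k'(k)$. In the set of $v_\ell$, choose such an arc between the sets of its terminals. Shrink all sets to compact connected subsets that retain these arcs and all adjacencies. Then thicken them to open sets without creating new adjacencies.

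As in~\cite{Sinden}, draw each edge of $D$ within the sets of its five vertices. Two edges can meet only in the set of a common endpoint, and rerouting there makes the drawing crossing-free. The set of a terminal avoids the boundary of its end cell, so it lies in that cell. The arc of $v_\ell$ avoids its walls and the boundary cycle. Hence $\calA$ has a loose drawing of degree at most $2k'$. Apply Theorem~\ref{thm:reduction} with this degree.
\end{proof}

\begin{proof}[of Theorem~\ref{thm:crossing}]
As usual, edges avoid other vertices, and every common interior point of two edges counts as a crossing. Put $q=2N(N-1)$, $W=8(q+1)^2$ and $c=Wq+\binom N2$. Replace each edge of the boundary cycle of $D$ by $W^2$ paths of length two, and each other edge by $W$ such paths. Join the terminals of each $\ell$ by a single \emph{light} edge. If $\calA$ is stretchable, this graph has a straight-line drawing with $c$ crossings.

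Conversely, take a drawing with edges of degree at most $k$ and at most $c$ crossings. For each edge of $D$, pick one of its paths independently at random. With probability at most $2c/W^2<1/(2q+2)$, two picked paths cross or a light edge crosses a picked boundary path. The expected number of crossings between light edges and picked paths is at most $c/W\le q+1/2$. By Markov's inequality, this number exceeds $q$ with probability at most $1-1/(2q+2)$.

So some choice avoids all these events. After shortcutting self-crossings, it gives a crossing-free drawing of $D$. Each light edge must cross the $2(N-1)$ walls of the other pseudolines. This accounts for $q$ crossings, so no light edge meets its own walls. Apply Theorem~\ref{thm:reduction} with degree $2k$.
\end{proof}

\section{Conclusion and Open Problems}

We showed that the \ER-hardness of stretchability persists for all curves of bounded degree. For concrete families, such as circular arcs or B\'ezier curves of fixed degree, a drawing is described by polynomially many reals and can be checked in polynomial time on a real RAM. By~\cite{EHM}, the three problems considered here are then \ER-complete.

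For arrangements, the family does not even have to contain segments. Two independent parameters suffice.

\begin{corollary}
Let $\mathcal F$ be a family of arcs of bounded degree that is closed under taking subarcs. Suppose that it contains the graphs, near $x=0$, of a smooth two-parameter family of functions $f_{a,b}$ for which $(a,b)\mapsto(f_{a,b}(0),f'_{a,b}(0))$ is a local diffeomorphism. Then deciding whether a simple arrangement has a drawing by arcs from $\mathcal F$ is \ER-hard.
\end{corollary}

\begin{proof}
After reparametrizing, $(f_{a,b}-f_{0,0})(x)=ax+b+O((|a|+|b|)x^2)$. As $\eps\to0$, the functions $\eps^{-2}(f_{\eps a,\eps^2b}-f_{0,0})(\eps x)$ converge to $ax+b$ in $C^1$ on bounded intervals. So every stretchable simple arrangement has a drawing in $\mathcal F$, and Theorem~\ref{thm:reduction} applies.
\end{proof}

Theorem~\ref{thm:graphs} needs the class to contain all segment graphs, and our proof relies on the topology of the plane. In particular, it does not settle the conjecture of~\cite{HMWW} on congruent copies of a convex body. We ask whether the plane can be dispensed with.

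\begin{openproblem}
For each fixed $k\ge3$, is it \ER-hard to distinguish sign matrices of sign rank at most three from those of sign rank greater than $k$?
\end{openproblem}

We made no attempt to optimize the exponent in Theorem~\ref{thm:main}.

\begin{openproblem}
Does Theorem~\ref{thm:main} hold for every $\eps<1$?
\end{openproblem}

\appendix
\section{Omitted Details}

\begin{lemma}\label{lem:generic}
One can compute in polynomial time short slopes $\sigma_\rho$, shifts and skeleton parameters such that the union of the patterns and the skeleton have only the multiple points stated in Section~3.
\end{lemma}

\begin{proof}
Each unwanted coincidence is the vanishing of a polynomial of bounded degree in a bounded number of parameters, and there are polynomially many of them. It suffices to show that none vanishes identically. We can then fix the parameters one at a time, each from a grid of polynomial size, while keeping all polynomials nonzero. Only triples of lines with distinct directions need attention.

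\emph{The patterns.} A triple that contains a ruler or a tent line, or lines from both copies, stops being concurrent when one shift is varied. Three concurrent main lines have slopes $-1,0,1$, so they meet in a lattice point. The determinant of any remaining triple has degree at most two in the $\sigma_\rho$. The only relation among at most three of these slopes is the irreducible cubic $\sigma_1\sigma_2\sigma_3=1$, so we may treat them as independent. A free line contains a fixed point for all slopes only if this is its own lattice point. The crossing of two free lines with different lattice points ranges over an open set. So every identically concurrent triple meets in a lattice point.

\emph{The skeleton.} Now the $\sigma_\rho\notin\{0,1\}$ are fixed and distinct. The parameters are the $\alpha_i$ with $i\ne0$, which we take from $[i,i+1/2]$ to keep the windows in order, the $\gamma_\rho$, and those $\beta_j$ with $j\ne0$ that do not belong to windows. Every $\beta_j$ with $j\ne0$ involves exactly one parameter other than the $\alpha_i$, with coefficient one.

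The diagonal through $(\alpha_{i'},\beta_{j'})$ contains $(\alpha_i,\beta_j)$ identically only if $\beta_j-\beta_{j'}=\alpha_i-\alpha_{i'}$. For $j\ne j'$, the left side involves a parameter other than the $\alpha_i$, or has coefficients $\pm\sigma_\rho$. Hence $j=j'$ and $i=i'$. In particular, the diagonals are distinct.

If two lines meet identically on $y=\sigma_\rho x+\gamma_\rho$, one of them involves $\gamma_\rho$. It is the horizontal line of a window of $\rho$, or the link at such a line. In the first case the point is the window, and the third line is its vertical line. In the second case the abscissa of the point is $(\sigma_\rho\alpha_i-\alpha_{i'})/(\sigma_\rho-1)$ with distinct nonzero $i,i'$, and its ordinate involves $\gamma_\rho$. The third line would have to be vertical or the horizontal line of a window of $\rho$. Either makes the abscissa a single $\alpha$, which is impossible.

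Finally, suppose that two main lines meet identically on $y=\sigma x$, where $\sigma=\sigma_\rho$. Depending on their directions, this means
\[
\beta_j=\sigma\alpha_i,\qquad \beta_j=\alpha_{i'}+(\sigma-1)\alpha_i,\qquad\text{or}\qquad(1-\sigma)\beta_j+\sigma\beta_{j'}=\sigma\alpha_{i'}.
\]
Comparing coefficients shows that first the $\beta$'s and then the $\alpha$'s are zero. So the point is the origin, which is also the only common point of two lines $y=\sigma_\rho x$.
\end{proof}

\end{document}
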